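\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}

\title{An NP Oracle Finds Remote Points\\ for Subspaces of Polynomial Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The remote point problem (Alon, Panigrahy and Yekhanin, 2009) asks for a vector far from a given $k$-dimensional subspace of $\F^n$. For $k=n^{\Omega(1)}$, the known deterministic polynomial-time algorithms over finite fields miss the optimal distance by a polynomial factor, even with an $\NP$ oracle. We solve the problem in $\mathbf{FP^{NP}}$ up to a polylogarithmic factor for all $k\le n^{\eps}$, where $\eps>0$ is an absolute constant. Over every fixed finite field, we find a point at distance $n/\polylog k$.

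The point is taken from a list that does not depend on the subspace. More precisely, for all large $N$ we construct in $\mathbf{FP^{NP}}$ an $N\times N$ matrix at distance $N^2/\polylog N$ from every matrix of rank $N^{\eps}$. Earlier constructions with distance $N^{2-o(1)}$ applied only to rank $N^{o(1)}$. We also obtain a function in $\mathbf{E^{NP}}$ that cannot be approximated with error $1/\poly(n)$ by $\F_2$-polynomials of degree $\Omega(n)$. The proofs combine the iterative win--win argument of Dvir, Golovnev and Weinstein with the decomposition of thin matrix products behind the recent algorithms for 3SUM and APSP.
\end{abstract}

\section{Introduction}

Let $\F$ be a finite field and let $V\subseteq\F^n$ be a subspace of dimension $k\le n/2$. A random vector lies at Hamming distance $\Omega(n)$ from $V$. The \emph{remote point problem} asks to find a far vector deterministically, given a basis of $V$. Alon, Panigrahy and Yekhanin~\cite{APY09} proposed it as a step towards explicit rigid matrices, and Arvind and Srinivasan~\cite{AS10} related it to lower bounds for circuits with help functions.

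The algorithm of~\cite{APY09} achieves distance $\Omega(\frac nk\log k)$. Volk~\cite{Vol26} recently improved this to
\begin{equation}\label{eq:known}
\Omega\left(\frac{n\log n}{\max\{k,\log n\}}\right).
\end{equation}
When $k$ is polynomially related to $n$, both bounds lose a factor of nearly $k$. An $\NP$ oracle is a natural resource for the problem, since it can test whether a candidate is far from $V$. But being far is a $\mathbf{coNP}$ property, so the oracle does not directly help to \emph{find} a candidate. To our knowledge, for $k=n^{\Omega(1)}$ no distance beyond $n^{1+o(1)}/k$ was known even with the oracle.

\paragraph{Matrix rigidity.}
The oblivious version of the problem asks for one short list that contains a far point for every $V$. Following Valiant~\cite{Val77}, let $\mathcal R_M(r)$ be the least number of entries of $M$ that must be changed to bring its rank down to $r$. The classical explicit bound for $N\times N$ matrices is $\Omega(\frac{N^2}{r}\log\frac Nr)$~\cite{Fri93,SSS97}. Assuming a theorem from a recent preprint, Tomar~\cite{Tom26} obtains $\frac{N^2}{r}2^{\Omega(\sqrt{\log r})}$. Both bounds lose a factor of nearly $r$.

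With an $\NP$ oracle, Alman and Chen~\cite{AC19} reached rigidity $\Omega(N^2)$ for rank $2^{(\log N)^{1/4-\eps}}$. Bhangale, Harsha, Paradise and Tal~\cite{BHPT20} raised the rank to $N^{\Omega(1/\log\log N)}$. Both results hold for infinitely many $N$. Later work brought the relative distance close to $1/2$~\cite{CL21,HV21}, again for rank $N^{o(1)}$. These constructions rely on an algorithm of Chan and Williams~\cite{CW16} for counting the ones in a low-rank matrix, and at polynomial rank that algorithm saves too little time.

\subsection{Our results}

Our main result replaces the loss of nearly $k$ in~\eqref{eq:known} by $\polylog k$. The formal statement is Theorem~\ref{thm:rpp}.

\begin{theorem}[Main Theorem, Informal]\label{thm:i1}
There is an absolute constant $\eps>0$ such that, over every fixed finite field, an $\mathbf{FP^{NP}}$ algorithm finds a point at distance $n/\polylog k$ from any given subspace of $\F^n$ of dimension $k\le n^\eps$.
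\end{theorem}

No distance exceeds $n$, so this settles the problem in $\mathbf{FP^{NP}}$ for these dimensions, up to the polylogarithmic factor. We derive it from an oblivious construction (Theorem~\ref{thm:rigid}).

\begin{theorem}[Rigidity at Polynomial Rank, Informal]\label{thm:i2}
For all large $N$ and all $2\le r\le N^\eps$, an $\mathbf{FP^{NP}}$ algorithm outputs $M\in\F^{N\times N}$ with $\mathcal R_M(r)\ge N^2/\polylog r$.
\end{theorem}

For infinitely many $N$, the construction also works in $\mathbf{FNP}$, which is the model of~\cite{BHPT20} (Theorem~\ref{thm:fnp}).

A further consequence concerns approximation by polynomials over $\F_2$. For functions in $\mathbf{E^{NP}}$, Viola~\cite{Vio20} proved a degree lower bound of $\Omega(n/\log^2n)$, and the rigid matrices above also give bounds that are $o(n)$. We obtain the optimal degree $\Omega(n)$, for error $1/\poly(n)$ (Corollary~\ref{cor:degree}).

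\paragraph{Related work.}
Our starting point is the work of Dvir, Golovnev and Weinstein~\cite{DGW19}, who construct rigid matrices from \emph{assumed} data structure lower bounds. We use their iterative win--win argument and their reduction from row rigidity to global rigidity. Playing PCPs against a time hierarchy is Williams' method~\cite{Wil13}, applied to rigidity in~\cite{AC19,BHPT20} and to remote points for circuits in~\cite{CHLR23}. To handle all input lengths, we use the diagonalization of Fortnow and Santhanam~\cite{FS16} and the refuter of Chen, Lyu and Williams~\cite{CLW20}.

The algebraic ingredient comes from the paper of Alman and Vassilevska Williams~\cite{AV26}, which uses Sch\"onhage's identity~\cite{Sch81} to compute selected entries of a thin matrix product. We use this identity in the shared form given by Karingula and Lovett~\cite{KL26}. Our contribution is to turn it into a certified \emph{rank reduction} procedure, and to show that this procedure can replace the counting algorithm.

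\subsection{Technical Overview}

The algorithm of~\cite{DGW19} repeatedly asks the oracle whether its current matrix is rigid. If so, it stops. If not, it obtains a sparse plus low-rank decomposition and uses it to produce the next matrix. Were it never to stop, the decompositions would combine into a data structure that is assumed not to exist. We run the same kind of process, but our decompositions combine into a fast nondeterministic algorithm. Such an algorithm can be ruled out unconditionally.

\paragraph{Rank reduction.}
As in~\cite{BHPT20}, suppose that a PCP proof is close to a matrix of rank $r$. The outcomes of the verifier's tests then form a low-rank matrix too. To beat the overhead of the PCP, we want to merge $K=\polylog r$ tests into one, that is, to take an entrywise product of $K$ low-rank matrices. The obstacle is that ranks multiply. Even the method of~\cite{CW16} pays rank $r^{\Theta(\log K)}$ for a saving of $K$, which is the source of the exponent $1/\log\log N$.

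We bring the rank back down after every multiplication. We write any large matrix $M$ of rank $r^6$ as a \emph{quadratic} expression in polylogarithmically many tables. The tables can be computed in less time than it takes to write down $M$. If one of them is rigid, we have found what we were looking for. Otherwise, we guess a rank-$r$ approximation to each table and check it entry by entry, which is affordable because the tables are small. Substituting the approximations gives a matrix of rank $r^2\polylog r\le r^3$ that is certifiably close to $M$. The entrywise product of two such matrices again has rank at most $r^6$, so we can continue. As in~\cite{DGW19}, the errors of successive rounds only add up.

\paragraph{Working row by row.}
We measure the error in the \emph{worst row}. This lets us cut a long computation into short epochs and give each epoch its own row, checked by a standard PCP of proximity. No rectangular PCP is needed. The process outputs a row-rigid matrix, which we then make globally rigid as in~\cite{DGW19}.

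\section{Discussion: Polylogarithmic Loss vs.\ Constant Loss}

We do not reach distance $\Omega(n)$ in Theorem~\ref{thm:i1} or $\Omega(N^2)$ in Theorem~\ref{thm:i2}. The loss comes from union bounds over the tables and over the merged tests. For rank $N^{O(1/\log\log N)}$, the distance in~\cite{BHPT20} therefore remains larger than ours. Our constant $\eps$ is very small, and we have not optimized it. The method needs thin matrix products, so it says nothing about $k=n/2$ or about the ranks needed for Valiant's circuit lower bounds. Removing the oracle also remains open.

\section{Organization}

Section~\ref{sec:prelim} gives definitions and the known results that we use. Section~\ref{sec:blocks} develops rank reduction and the resulting fast verifier. Section~\ref{sec:main} derives the main theorems. Appendix~\ref{app} proves three known statements in the forms that we need.

\section{Setup and Preliminaries}\label{sec:prelim}

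We fix a finite field $\F$. Logarithms are in base $2$. The rank parameter $r$ is sufficiently large unless stated otherwise. Constant factors and the threshold for $r$ may depend on $\F$. The exponents hidden in $\poly$ and $\polylog$ never depend on $\F$ or on the error parameter $\delta$. Time is measured on a RAM with logarithmic word size.

\subsection{Approximations and Requests}

A \emph{factorization of width $\rho$} of $X\in\F^{h\times w}$ is a pair $P\in\F^{h\times\rho}$, $Q\in\F^{\rho\times w}$ with $X=PQ$. Factorizations of widths $\rho$ and $\rho'$ immediately give one of width $\rho+\rho'$ for the sum, and one of width $\rho\rho'$ for the entrywise product. We write $\dist$ for Hamming distance, and
\[
\Delta(X,X')=\max_i\ \dist(X_i,X'_i)/w
\]
for the largest relative distance between corresponding rows.

\begin{definition}[Row rigidity]
An \emph{$(r,\delta)$-approximation} of $X$ is a factorization of width $r$ of a matrix $\widetilde X$ with $\Delta(X,\widetilde X)\le\delta$. If none exists, $X$ is \emph{$(r,\delta)$-row rigid}. Equivalently, every subspace of dimension at most $r$ is at distance more than $\delta w$ from some row of $X$.
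\end{definition}

\begin{definition}[Requests]
Our procedures are deterministic and read a certificate from left to right. To \emph{request} a matrix $X$ that it has computed in full, a procedure reads the next part of the certificate as a factorization of width $r$. It rejects unless this is an $(r,\delta)$-approximation of $X$. The check counts towards the running time.
\end{definition}

The next statement is proved in Appendix~\ref{app}.

\begin{proposition}[Row to global rigidity~\cite{DGW19}]\label{prop:global}
Given an $(r,\delta)$-row rigid matrix with $\poly(r)$ rows and $w\le\poly(r)$ columns, one can compute in time $\poly(r)$ a matrix $X'\in\F^{h'\times w}$ with $\mathcal R_{X'}(r)=\Omega(\delta h'w/\log^2r)$.
\end{proposition}

\subsection{Thin Matrix Products}

\begin{proposition}[\cite{Cop82}, see also~\cite{Wil14,AC19}]\label{prop:cop}
There is an absolute constant $c_0$ such that for $s,t\ge\rho^{10}$, an $s\times\rho$ matrix and a $\rho\times t$ matrix over $\F$ can be multiplied in time $O(st\log^{c_0}(st))$.
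\end{proposition}

The cited result is for $s=t$. The general case follows by covering the output with squares.

For arrays $u,v\in\F^{B\times D}$ with rows $u_x,v_y$, let $f_{xy}(u,v)=\langle u_x,v_y\rangle$. The \emph{rank} of a bilinear form in $(u,v)$ is the least number of products $\alpha(u)\beta(v)$ of linear forms that sum to it. The following is a $6\times6$ version of the multiplication rule of~\cite{KL26}. It is also proved in Appendix~\ref{app}.

\begin{proposition}[\cite{Sch81,AV26,KL26}]\label{prop:base}
Let $B_0=576\cdot6^{575}<2^{1500}$. For $u,v\in\F^{B_0\times25}$ there is a space $S_0$ of bilinear forms, with $\dim S_0\le B_0^2/16$, such that every $f_{xy}$ is the sum of a form of rank at most one and a form in $S_0$.
\end{proposition}

\subsection{Machines, Codes and Assignment Testers}\label{sec:tools}

We use three standard facts.
\begin{itemize}
\item A nondeterministic RAM or multitape machine running in time $T$, where $T$ is at least the input length, can be simulated by a two-tape nondeterministic Turing machine in time $T\log^{O(1)}T$. The exponent is absolute~\cite{GS89,BGW70}.
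\item Any $\ell$ steps of a fixed multitape Turing machine can be simulated by a circuit of size $O(\ell\log\ell)$, constructible in polynomial time~\cite{PF79}.
\item There are systematic binary codes of constant rate and constant relative distance whose encoding circuits have linear size and are constructible in polynomial time~\cite{Spi96}.
\end{itemize}
We also need PCPs of proximity of nearly linear size.

\begin{proposition}[\cite{BS08,Din07,GM07}]\label{prop:pcpp}
There are a constant $q$ and a polynomial-time algorithm with the following behavior. Given a satisfiable circuit $C(z)$ of size $S$, it outputs at most $S\log^{O(1)}S$ constraints on $z$ and on at most $S\log^{O(1)}S$ auxiliary Boolean variables $\pi$, such that:
\begin{enumerate}
\item each constraint depends on at most $q$ variables, and each variable affects at most $q$ constraints;
\item if $C(z)=1$, then some $\pi$ satisfies all constraints;
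\item if $(z,\pi)$ violates $v$ constraints, then $z$ is within distance $O(v)$ of an input accepted by $C$.
\end{enumerate}
\end{proposition}

The bound on the occurrences of a variable comes from a standard transformation, recalled in Appendix~\ref{app}.

\section{Main Building Blocks}\label{sec:blocks}

In Section~\ref{sec:reduce} we use requests to reduce the rank of a matrix at the cost of a few errors. In Section~\ref{sec:speed} we use this to verify a computation in less time than the computation takes.

\subsection{Certified Rank Reduction}\label{sec:reduce}

We first amplify Proposition~\ref{prop:base}. The proof splits a Kronecker power into two parts, as in~\cite{Alm21,AV26}.

\begin{lemma}\label{lem:gadget}
For $g\ge1$ let $B=B_0^g$, $D=25^g$ and $d=12^g$. There are linear forms $\alpha_{xyj},\beta_{xyj}$, bilinear forms $\gamma_\omega$ indexed by a set $\Omega$ with $|\Omega|\le2^{-g}B^2$, and scalars $c_\omega(x,y)$, such that for all $u,v\in\F^{B\times D}$ and $x,y\in[B]$,
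\begin{equation}\label{eq:gadget}
f_{xy}(u,v)=\sum_{j=1}^d\alpha_{xyj}(u)\beta_{xyj}(v)+\sum_{\omega\in\Omega}c_\omega(x,y)\gamma_\omega(u,v).
\end{equation}
All of these can be computed in time $\poly(B)$.
\end{lemma}

\begin{proof}
For $x,y\in[B_0]$ write $f_{xy}=\lambda_{xy}+\sigma_{xy}$, where $\lambda_{xy}$ has rank at most one and $\sigma_{xy}\in S_0$. Since $f_{xy}$ has rank $25$, the form $\sigma_{xy}$ has rank at most $26$. Identify $\F^{B\times D}$ with $(\F^{B_0\times25})^{\otimes g}$. For $x,y\in[B_0]^g$ we then have
\[
f_{xy}=\bigotimes_{i=1}^g(\lambda_{x_iy_i}+\sigma_{x_iy_i}).
\]
Expand this into $2^g$ terms, indexed by the set $I$ of positions where $\sigma$ is chosen.

The terms with $|I|\le g/2$ have total rank at most $2^g26^{g/2}\le d$. For a fixed $I$ with $|I|>g/2$, the terms for all pairs $(x,y)$ lie in one tensor product space. Its factors are $S_0$ at the positions in $I$, and the span of the $B_0^2$ forms $\lambda$ elsewhere. Its dimension is at most $16^{-|I|}B^2\le4^{-g}B^2$. The sum of these spaces over all such $I$ has dimension at most $2^{-g}B^2$, and we take the $\gamma_\omega$ to be a basis of it. All coefficients are found by linear algebra in dimension $\poly(B)$.
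\end{proof}

\begin{theorem}[Rank reduction]\label{thm:reduce}
For every constant $b\ge1$ there is a procedure with the following properties. It receives $r$, $\delta$ and a factorization of width at most $r^6$ of $M\in\F^{h\times w}$, where $r^{10000}\le h,w\le\poly(r)$.
\begin{enumerate}
\item It runs in time $O(hw/\log^br)$.
\item It makes $\polylog r$ requests, each for a matrix with at most $2h$ rows and $2w$ columns.
\item If no request causes it to reject, it outputs a factorization of width at most $r^3$ of a matrix $M'$ with $\Delta(M,M')\le\delta\cdot\polylog r$.
\end{enumerate}
The exponents in $\polylog r$ depend only on $b$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:gadget} with $g=\lceil(b+c_0+1)\log\log r\rceil$, and set $m=\lceil6\log r/g\rceil$. Then $B=\polylog r$ and $B^m\le B\cdot B_0^{6\log r}\le r^{9001}$. Add zero rows and columns so that $B^m$ divides $h$ and $w$. This at most doubles each of them, and removing the padding at the end at most doubles $\Delta$.

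Index the rows by $x=(x_1,\dots,x_m,x_*)$, where $x_i\in[B]$ and $x_*\in[h/B^m]$. Index the columns by $y$ in the same way. We write $x_{-i}$ for $x$ without $x_i$, and $x_{\le i}$ and $x_{<i}$ for its prefixes.

\medskip\noindent\emph{The decomposition.}
For $0\le i\le m$ we define vectors $U_i(x;y_{\le i})$ and $V_i(y;x_{\le i})$ in $\F^{R_i}$, and put
\[
M_i(x,y)=\langle U_i(x;y_{\le i}),V_i(y;x_{\le i})\rangle.
\]
The given factorization, padded to width $R_0=r^6$, supplies $U_0$ and $V_0$. Thus $M_0=M$.

For step $i\ge1$, fix $x_{-i}$ and $y_{-i}$. As $x_i$ ranges over $[B]$, the vectors $U_{i-1}(x;y_{<i})$ form a $B\times R_{i-1}$ array. Pad it with zero columns and cut it into arrays $u^1,\dots,u^p\in\F^{B\times D}$, where $p=\lceil R_{i-1}/D\rceil$. These depend only on $(x_{-i},y_{<i})$. Likewise, $V_{i-1}$ gives arrays $v^1,\dots,v^p$ that depend only on $(y_{-i},x_{<i})$. By construction, $M_{i-1}(x,y)=\sum_tf_{x_iy_i}(u^t,v^t)$. Define
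\[
U_i=\big(\alpha_{x_iy_ij}(u^t)\big)_{j,t},\qquad
V_i=\big(\beta_{x_iy_ij}(v^t)\big)_{j,t},\qquad
W_{i,\omega}(x_{-i},y_{-i})=\sum_t\gamma_\omega(u^t,v^t).
\]
Then $U_i$ depends only on $(x;y_{\le i})$ and $V_i$ only on $(y;x_{\le i})$, as required. By~\eqref{eq:gadget},
\[
M_{i-1}(x,y)=M_i(x,y)+\sum_\omega c_\omega(x_i,y_i)W_{i,\omega}(x_{-i},y_{-i}).
\]
Since $d/D\le2^{-g}$, we have $R_i=dp\le2^{-g}R_{i-1}+d$. Hence $R_i\le2^{-gi}r^6+2d$, and in particular $R_m\le2d+1\le B$.

Let $\Phi_j$ and $\Psi_j$ be the $j$th coordinates of $U_m$ and $V_m$. Summing over $i$ gives
\begin{equation}\label{eq:decomp}
M(x,y)=\sum_{j=1}^{R_m}\Phi_j(x,y_{\le m})\Psi_j(x_{\le m},y)+\sum_{i=1}^m\sum_{\omega\in\Omega}c_\omega(x_i,y_i)W_{i,\omega}(x_{-i},y_{-i}).
\end{equation}
We regard $\Phi_j$, $\Psi_j$ and $W_{i,\omega}$ as matrices of sizes $h\times B^m$, $B^m\times w$ and $(h/B)\times(w/B)$, and call them \emph{tables}. There are at most $2B+mB^2=\polylog r$ tables. The procedure computes and requests each of them. It defines $M'$ by substituting the approximations into~\eqref{eq:decomp}.

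\medskip\noindent\emph{Width and error.}
Repeating rows or columns of a matrix preserves the width of a factorization. Each term of the first sum therefore has width $r^2$ after the substitution. The matrix $c_\omega(x_i,y_i)$ has a factorization of width $B$, so each term of the second sum has width $Br$. The total width is at most $Br^2+mB^3r\le r^3$.

Now fix a row $x$ and choose $y$ uniformly. In~\eqref{eq:decomp}, each table is read in one fixed row and at a uniformly distributed column. By a union bound, $\Delta(M,M')\le(2B+mB^2)\delta$.

\medskip\noindent\emph{Running time.}
Computing all $U_i$ and $V_i$ directly takes time $O((h+w)B^mr^8)$, which is $O(hw/r)$. The same bound covers checking the approximations of all $\Phi_j$ and $\Psi_j$ by direct multiplication, and writing the output.

It remains to handle the tables $W_{i,\omega}$. Fix $x_{<i}$ and $y_{<i}$, which selects an $(h/B^i)\times(w/B^i)$ submatrix of $W_{i,\omega}$. Within it, the arrays $u^t$ depend only on the row, and the arrays $v^t$ only on the column. As $\gamma_\omega$ is bilinear, this submatrix has a factorization of width $pBD\le r^7$. Writing all these factorizations takes time $O((h+w)B^mr^8)$. Both sides of each submatrix are at least $r^{999}$, so Proposition~\ref{prop:cop} computes it in time $O(\log^{c_0}r)$ per entry. The same proposition lets us check the approximation of $W_{i,\omega}$ at the same cost per entry. These tables have at most $m2^{-g}hw$ entries in total, and
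\[
m2^{-g}hw\log^{c_0}r=O(hw/\log^br).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:circuit}
Let $b,h,w$ be as in Theorem~\ref{thm:reduce}. Consider an arithmetic circuit over $\F$ with $s$ gates of fan-in two. Let $E$ be the result of applying it entrywise to $h\times w$ matrices that are given by factorizations of width at most $r^3$. There is a procedure that runs in time $O(shw/\log^br)$ and makes $s\cdot\polylog r$ requests, each of size at most $2h\times2w$. Unless a request causes it to reject, it outputs a factorization of width at most $r^3$ of a matrix $\widetilde E$ with $\Delta(E,\widetilde E)\le s\delta\cdot\polylog r$.
\end{corollary}

\begin{proof}
Constants are matrices of width one. Process the gates in order. At each gate, form the sum or entrywise product of the two matrices stored at its inputs. This has width at most $r^6$. Apply Theorem~\ref{thm:reduce} and store the result. Each application changes at most a $\delta\cdot\polylog r$ fraction of each row. At a position that no application changes, every gate holds its correct value.
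\end{proof}

\subsection{From Rank Reduction to Fast Verification}\label{sec:speed}

For the rest of the paper, set
\[
\ell=r^{10001},\qquad T=\ell^a,\qquad G=\ell^{a-1}r^2.
\]
Here $a\ge7$ is an absolute integer, large enough that the constructions of Section~\ref{sec:tools} take time $O(\ell^{a-1})$ on objects of size $\ell\cdot\polylog r$. We consider inputs $x$ that specify $r$ and have length at most $2G$.

\begin{theorem}[Fast verification]\label{thm:speed}
Let $\cM$ be a two-tape nondeterministic Turing machine that runs in time $T\cdot\polylog r$ on these inputs, and let $b\ge1$ be a constant. There are a constant $c$, independent of $\F$, and a deterministic verifier $A$ such that the following hold with $\delta=\log^{-c}r$.
\begin{enumerate}
\item $A$ uses a certificate of $G$ bits, runs in time $O(T/\log^br)$ and makes $\polylog r$ requests.
\item If $A$ accepts $x$ with some certificate, then $\cM$ accepts $x$.
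\item If $\cM$ accepts $x$, then $x$ has an \emph{honest triple} $(\Sigma,Z,\Pi)$, consisting of a string and two matrices. Honest triples have size $\poly(r)$ and can be recognized in time $\poly(r)$. For any honest triple, $A$ accepts every certificate that consists of $\Sigma$, then $(r,\delta)$-approximations of $Z$ and $\Pi$, then an $(r,\delta)$-approximation of each matrix that $A$ requests, and then padding.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Cutting the computation into blocks.}
We follow the idea of~\cite{HPV77}. Let $\cM$ idle after it halts. Divide time into $h=\ell^{a-1}\polylog r$ \emph{epochs} of $\ell$ steps, with $h\ge\ell^{a-1}$. Divide the two tapes, taken to be two-way infinite, into \emph{segments} of $\ell$ cells. During an epoch, each head stays within its starting segment and the two adjacent ones. These six segments form the \emph{window} of the epoch.

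A \emph{skeleton} $\Sigma$ lists the state and the head positions at every epoch boundary. It is \emph{valid} if it begins with the initial state and positions, ends in the accepting state, and moves each head by at most $\ell$ cells per epoch. We record the rest of a computation in \emph{blocks}, which are binary strings of one fixed length $\Theta(\ell)$.
\begin{itemize}
\item The \emph{public} blocks are determined by $x$. They are the segments that hold $x$, one blank segment, and $O(\ell^4)$ control blocks. There is one control block for each choice of the states and of the head positions within the window, at the start and at the end of an epoch.
\item Each epoch has seven \emph{private} blocks. Six hold the segments of its window at the end of the epoch, and one holds its nondeterministic choices.
\end{itemize}
There are $O(h)$ blocks in total. A valid skeleton assigns $14$ blocks to each epoch: its control block, its seven private blocks, and the six blocks that hold the most recent earlier contents of its window. For a segment that lies in no earlier window, the last of these is a public block. All these lists can be computed from $\Sigma$ in time $h\cdot\polylog r$.

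Call a $14$-tuple of blocks \emph{legal} if it describes $\ell$ correct steps of $\cM$. By induction on the epochs, $\cM$ accepts $x$ if and only if some valid skeleton and some choice of private blocks make every epoch legal.

\medskip\noindent\emph{The constraints.}
Encode the blocks with the systematic code of Section~\ref{sec:tools}. Its length and minimum distance are $\Theta(\ell)$. Let $C$ be a circuit that accepts $14$ strings exactly when they are the encodings of a legal tuple. It has size $\ell\cdot\polylog r$, and it is satisfiable because an idle epoch is legal. Apply Proposition~\ref{prop:pcpp} to $C$. Let $p\le\ell\cdot\polylog r$ be the total number of variables.

We call $(\Sigma,Z,\Pi)$ honest if the following hold:
\begin{itemize}
\item $\Sigma$ is a valid skeleton;
\item $Z$ is a $0/1$ matrix with one row per block, and its public rows are the correct codewords;
\item $\Pi$ is a $0/1$ matrix with one row per epoch;
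\item for each epoch, its $14$ rows of $Z$ together with its row of $\Pi$ satisfy all constraints.
\end{itemize}
If $\cM$ accepts $x$, then such a triple exists.

Choose a constant $b'$ so that $h$ times the larger of $\ell$ and the number of constraints is $O(T\log^{b'}r)$. Let $K=\lceil\log^{b+b'+c_0}r\rceil$. Add always-true constraints so that the constraints split into $w$ groups of $K$ each, with
\[
Kw\ge\ell\qquad\text{and}\qquad hKw=O(T\log^{b'}r).
\]
Then $h,w\ge r^{10000}$. Set $\tau=\ell/(K\log r)$.

\medskip\noindent\emph{The verifier.}
Let $\chi(t)=t^{|\F|-1}$. This map sends $\F$ to $\{0,1\}$ and fixes $0$ and $1$. We apply it to vectors coordinatewise. The verifier $A$ works as follows.
\begin{enumerate}
\item[(a)] Read $\Sigma$ and check that it is valid.
\item[(b)] Read factorizations of width $r$ of two matrices $\widetilde Z$ and $\widetilde\Pi$. Check that each public row of $\widetilde Z$ is within relative distance $\delta$ of the correct codeword.
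\item[(c)] Form a factorization of width $15r$ of the matrix $Y\in\F^{h\times p}$ whose $i$th row is the concatenation of the $14$ rows of $\widetilde Z$ assigned to epoch $i$ and the $i$th row of $\widetilde\Pi$.
\item[(d)] Let $E\in\{0,1\}^{h\times w}$ have $E(i,j)=1$ exactly when $\chi(Y_i)$ satisfies all constraints in group $j$. Use Corollary~\ref{cor:circuit}, with exponent $b+b'$, to obtain a factorization of a matrix $\widetilde E$ close to $E$.
\item[(e)] Compute $\widetilde E$ in full. Accept if each of its rows has at most $\tau$ entries different from $1$.
\end{enumerate}

We justify step (d). Give every constraint exactly $q$ arguments by adding arguments that it ignores. Fix $k\in[K]$ and consider the $k$th constraint of each group $j$. For each argument position, the value of that argument in $Y_i$, as a function of $(i,j)$, is a matrix made of columns of $Y$. It has width $15r$. Each of the $2^q$ bits of the constraint's truth table depends only on $j$, and so is a matrix of width one. A circuit of constant size applies $\chi$ to the arguments and evaluates the truth table. Multiplying over all $k$, we obtain $E$ by an entrywise circuit with $O(K)$ gates.

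Consequently $\Delta(E,\widetilde E)\le\eta$, where $\eta=\delta\cdot\polylog r$ with an exponent independent of $\delta$. Since $w,p\le\ell\cdot\polylog r$, we can now fix $c\ge1$ so large that
\begin{equation}\label{eq:c}
\eta w\le\tau/2\qquad\text{and}\qquad q\delta p\le\tau/2.
\end{equation}

\medskip\noindent\emph{Resources.}
The certificate contains $\Sigma$ and $\polylog r$ factorizations of $O(hr)$ bits each. Its length is thus $\ell^{a-1}r\cdot\polylog r\le G$. Checking the public rows takes time $O((G+\ell^5)r)$. Together with building the constraints and the input factorizations for (d), steps (a)--(c) take time $O(\ell^{a-1}r^4)=O(T/r)$. Step (d) takes time $O(Khw/\log^{b+b'}r)$. Step (e) takes time $O(hw\log^{c_0}r)$ by Proposition~\ref{prop:cop}. Both are $O(T/\log^br)$, which proves item 1.

\medskip\noindent\emph{Soundness.}
Suppose that $A$ accepts. By~\eqref{eq:c}, each row of $E$ has at most $2\tau$ zeros. So each $\chi(Y_i)$ violates at most $2K\tau=o(\ell)$ constraints. By Proposition~\ref{prop:pcpp}, the $14$ rows of $\chi(\widetilde Z)$ assigned to any epoch are within distance $o(\ell)$ of the encodings of a legal tuple. This is less than half the minimum distance, so these encodings are the unique nearest codewords. In particular, all epochs that use a given row decode it to the same block. By step (b), the public rows decode correctly. The decoded blocks make every epoch legal, so $\cM$ accepts $x$. This proves item 2.

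\medskip\noindent\emph{Completeness.}
Take a certificate as in item 3. It passes steps (a) and (b), and no request causes rejection. Each $\chi(Y_i)$ differs from a satisfying assignment in at most $\delta p$ variables. It therefore violates at most $q\delta p\le\tau/2$ constraints, and each row of $E$ has at most $\tau/2$ zeros. By~\eqref{eq:c}, step (e) accepts.
\end{proof}

\section{Remote Points and Rigidity}\label{sec:main}

We now find a true statement that the fast verifier cannot be made to accept. Any attempt to write a certificate for it must stop at a matrix that has no approximation.

\subsection{Row Rigidity}

\begin{theorem}\label{thm:row}
There are an absolute constant $c$ and an algorithm with an $\NP$ oracle that, for every sufficiently large $r$, outputs an $(r,\log^{-c}r)$-row rigid matrix over $\F$ in time $\poly(r)$.
\end{theorem}

\begin{proof}
Let $\cU(e,x,y)$ be a universal RAM that runs the deterministic program $e$ on input $x$ and certificate $y\in\{0,1\}^G$. It accepts if the simulation accepts within $T$ steps of $\cU$, and rejects otherwise. For fixed $e$, the overhead of the simulation is at most a factor $O(\log r)$.

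Consider inputs $x_t=(r,e,t)$, where $|e|\le r$ and $t\in\{0,1\}^G$ is also read as an integer. As in~\cite{FS16,CLW20}, define a language $L$ by declaring $x_t\in L$ exactly when both of the following hold:
\begin{enumerate}
\item[(i)] $\cU(e,x_0,t)$ rejects;
\item[(ii)] $t=2^G-1$, or $\cU(e,x_{t+1},y)$ accepts for some $y$.
\end{enumerate}
A nondeterministic RAM decides $L$ in time $O(T)$. Hence some two-tape nondeterministic machine $\cM$, independent of $\F$, decides it in time $T\cdot\polylog r$. Apply Theorem~\ref{thm:speed} with $b=2$ to obtain $A$ and $c$. From now on, let $e$ be the program of $A$. For large $r$, the machine $\cU$ simulates it to completion.

Call $x_t$ \emph{certified} if $A$ accepts it with some certificate. This is an $\NP$ predicate, and every certified input is in $L$. We claim that $x_0$ is not certified. Otherwise, (ii) and induction show that every $x_t$ is certified and so lies in $L$. Then (i) says that $A$ rejects $x_0$ with every certificate $t$, a contradiction. This proves the claim, and it follows that (i) holds for every $t$.

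If $x_{2^G-1}$ is not certified, let $x=x_{2^G-1}$. Otherwise, binary search with the oracle finds $t$ such that $x_t$ is not certified and $x_{t+1}$ is certified, and we let $x=x_t$. In both cases $x\in L$ and $x$ is not certified.

Now run the following process, in the manner of~\cite{DGW19}.
\begin{enumerate}
\item Use the oracle to find an honest triple $(\Sigma,Z,\Pi)$ for $x$. Start a certificate with $\Sigma$.
\item Let $X$ be the next \emph{target}. The first two targets are $Z$ and $\Pi$. Each later target is the next matrix that $A$ requests when run on the certificate written so far.
\item Ask the oracle whether $X$ has an $(r,\log^{-c}r)$-approximation. If it has none, output $X$. Otherwise, find one with the oracle, append it to the certificate, and return to step 2.
\end{enumerate}
There are at most $\polylog r$ targets, each of size $\poly(r)$. If all of them had approximations, then $x$ would be certified, by item 3 of Theorem~\ref{thm:speed}. So the process outputs a matrix, and this matrix is row rigid by definition.
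\end{proof}

\subsection{Square Matrices}

\begin{theorem}\label{thm:rigid}
There are absolute constants $\eps,c>0$ such that for every finite field $\F$, some algorithm with an $\NP$ oracle does the following in time $\poly(N)$. Given a sufficiently large $N$ and any integer $2\le r\le N^\eps$, it outputs $M\in\F^{N\times N}$ with
\[
\mathcal R_M(r)=\Omega(N^2/\log^cr).
\]
\end{theorem}

\begin{proof}
If $r$ is below the threshold of the preceding results, replace it by that threshold. This changes only the hidden constant. Theorem~\ref{thm:row} and Proposition~\ref{prop:global} give $X'\in\F^{h\times w}$ with $h,w\le r^C$ and $\mathcal R_{X'}(r)=\Omega(hw/\log^cr)$, for absolute constants $C$ and $c$. Set $\eps=1/C$, so that $h,w\le N$.

Let $M$ consist of a $\lfloor N/h\rfloor\times\lfloor N/w\rfloor$ grid of copies of $X'$, padded with zeros. The copies are disjoint and cover at least $N^2/4$ entries. To bring the rank of $M$ down to $r$, one must do so in every copy. Adding up the changes in the copies gives the bound.
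\end{proof}

\begin{theorem}\label{thm:fnp}
There are absolute constants $\eps,c>0$ such that for every finite field $\F$, some nondeterministic polynomial-time machine does the following for infinitely many $N$. On input $1^N$ it has an accepting path, and on every accepting path it outputs $M\in\F^{N\times N}$ with $\mathcal R_M(N^\eps)=\Omega(N^2/\log^cN)$.
\end{theorem}

\begin{proof}
The function $T=T(r)$ is a polynomial. By~\cite{Zak83}, some unary language $L$ is decidable by a nondeterministic Turing machine in time $O(T)$, but not in time $o(T)$. Apply Theorem~\ref{thm:speed} to a two-tape machine for $L$. Choose $b$ so large that a nondeterministic Turing machine can guess a certificate and simulate $A$ in time $o(T)$. Then for infinitely many $r$, the input $1^r$ is in $L$ and is not certified.

Fix such an $r$. Consider all ways of choosing an honest triple and then approximations of successive targets. Let $j(r)<r$ be the largest number of targets that can be approximated in this way. After any $j(r)$ successful steps there is a further target, since $1^r$ is not certified. By maximality, this target is row rigid.

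Fix a large absolute integer $C$. On input $1^N$ with $N=r^C+j$ and $0\le j<r$, the machine guesses and checks an honest triple and approximations of the first $j$ targets. It computes the next target, applies Proposition~\ref{prop:global}, and tiles the result as in Theorem~\ref{thm:rigid}. It rejects if any step fails. For $N=r^C+j(r)$ the conclusion holds with $\eps=1/(2C)$.
\end{proof}

\subsection{Remote Points}

\begin{theorem}\label{thm:rpp}
Let $\eps$ and $c$ be as in Theorem~\ref{thm:rigid}. For every finite field $\F$ there is a polynomial-time algorithm with an $\NP$ oracle that does the following for all sufficiently large $n$. Given a basis of a subspace $V\subseteq\F^n$ of dimension $2\le k\le n^\eps$, it outputs a vector at distance $\Omega(n/\log^ck)$ from $V$.
\end{theorem}

\begin{proof}
Construct $M$ by Theorem~\ref{thm:rigid}, with $N=n$ and $r=k$. Replacing each row by a nearest vector of $V$ gives a matrix of rank at most $k$. Hence
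\[
\sum_i\dist(M_i,V)\ge\mathcal R_M(k)=\Omega(n^2/\log^ck).
\]
Compute each $\dist(M_i,V)$ with the oracle, and output a row for which it is largest.
\end{proof}

\subsection{Polynomials of Linear Degree}

\begin{corollary}\label{cor:degree}
There are constants $\gamma,c'>0$ and a function $f\in\mathbf{E^{NP}}$ such that for all large $n$, every polynomial over $\F_2$ of degree at most $\gamma n$ disagrees with $f$ on at least an $n^{-c'}$ fraction of $\{0,1\}^n$.
\end{corollary}

\begin{proof}
For even $n$, let $N=2^{n/2}$ and $r=\lfloor N^\eps\rfloor$. Let $M$ be the matrix of Theorem~\ref{thm:rigid} over $\F_2$, and set $f(x,y)=M(x,y)$ for $x,y\in\{0,1\}^{n/2}$. This is computable in time $2^{O(n)}$ with an $\NP$ oracle.

A monomial in $(x,y)$ defines a matrix of rank one. A polynomial of degree at most $\gamma n$ therefore defines a matrix of rank at most $\sum_{i\le\gamma n}\binom ni$, which is at most $r$ for a small enough constant $\gamma$. So it disagrees with $f$ on an $\Omega(n^{-c})$ fraction of the inputs. For odd $n$, let $f$ ignore its last bit and apply the even case to both values of that bit, decreasing $\gamma$ slightly. Take $c'=c+1$.
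\end{proof}

\appendix
\section{Proofs of the Known Ingredients}\label{app}

The three arguments below are adapted from~\cite{KL26}, \cite{DGW19} and~\cite{PY91}, respectively.

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Let $L=576$. Index the rows of $u$ by pairs $(a,\xi)\in[L]\times[6]^{L-1}$. Split the rows of $v$ into $L$ groups of size $6^{L-1}$. Fix one group and index its rows by $\eta\in[6]^{L-1}$.

View each row as a $5\times5$ array. Extend $u_{a,\xi}$ to a $6\times6$ array $\hat u_{a,\xi}$ whose last column is zero and whose columns each sum to zero. Extend $v_\eta$ to a $6\times6$ array $\hat v_\eta$ whose last row is zero and whose rows each sum to zero. Both extensions are linear, and
\[
\sum_{i,j}\hat u_{a,\xi}(i,j)\hat v_\eta(i,j)=\langle u_{a,\xi},v_\eta\rangle.
\]
For $x,y\in[6]^L$, define linear forms in $u$ and in $v$ by
\[
P(x,y)=\sum_{b=1}^L\hat u_{b,x_{-b}}(x_b,y_b),\qquad Q(x,y)=\sum_{b=1}^L\hat v_{y_{-b}}(x_b,y_b).
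\]
Fix $a$, $x_{-a}=\xi$ and $y_{-a}=\eta$, and let $(x_a,y_a)=(i,j)$ vary. The terms with $b\ne a$ do not depend on $j$ in $P$, and do not depend on $i$ in $Q$. So $P=\hat u_{a,\xi}(i,j)+s_i$ and $Q=\hat v_\eta(i,j)+t_j$ for some linear forms $s_i(u)$ and $t_j(v)$. The zero-sum conditions cancel the cross terms, and we get
\[
\sum_{i,j}PQ=\langle u_{a,\xi},v_\eta\rangle+\Big(\sum_is_i\Big)\Big(\sum_jt_j\Big).
\]
Let $S_0$ be spanned by the products $P(x,y)Q(x,y)$, over all $x,y$ and all $L$ groups. The last display gives the required decomposition, and $\dim S_0\le L\cdot6^{2L}=(36/L)B_0^2=B_0^2/16$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Let $X\in\F^{h\times w}$ be the given matrix. After adding zero rows, we may assume $h\ge r$. Set $t=\lceil\log h\rceil$ and $s=\lceil\log h/\log t\rceil\le t$. Let $\K$ be the smallest extension of $\F$ with $|\K|\ge t^2+2$. Then $|\K|=O(\log^2r)$ and $|\K|^s\le t^{3s}\le(th)^3$.

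Fix $H\subseteq\K$ of size $t$. Since $t^s\ge h$, interpolation gives a polynomial map $P\colon\K^s\to\K^w$, of degree less than $t$ in each variable, that takes every row of $X$ as a value on $H^s$. Fix an $\F$-linear map $\varphi\colon\K\to\F$ that is the identity on $\F$. Let $X'$ have the rows $X'_z=\varphi(P(z))$ for $z\in\K^s$.

The total degree of $P$ is less than $|\K|-1$, so $\sum_{\lambda\in\K}P(p+\lambda z)=0$ for all $p,z\in\K^s$. Let $V\subseteq\F^w$ be a subspace of dimension at most $r$. Choose $p\in H^s$ such that $P(p)$ is a row of $X$ at distance more than $\delta w$ from $V$. This row equals $-\sum_{\lambda\ne0}X'_{p+\lambda z}$. Distance to a subspace is subadditive, so
\[
\delta w<\sum_{\lambda\ne0}\dist(X'_{p+\lambda z},V)\qquad\text{for every }z.
\]
For uniform $z$ and $\lambda\ne0$, the point $p+\lambda z$ is uniform. The average distance of a row of $X'$ from $V$ is therefore at least $\delta w/|\K|$. This holds for every $V$, which proves the claim.
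\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pcpp}]
The assignment tester of~\cite{Din07}, which builds on~\cite{BS08} (see also~\cite{GM07}), outputs $S\log^{O(1)}S$ constraints of constant arity in polynomial time. We write its auxiliary symbols in binary. It satisfies item 2. Moreover, for a constant $\kappa>0$, every $(z,\pi)$ violates a fraction of the constraints that is at least $\kappa$ times the relative distance of $z$ from $C^{-1}(1)$. Repeat the list until it has at least $|z|$ constraints. The number of violated constraints is then at least $\kappa\cdot\dist(z,C^{-1}(1))$.

Replace each occurrence of a variable by a fresh auxiliary copy. A variable together with its copies forms a \emph{cloud}. On each cloud, place a bounded-degree expander in which every set of at most half the vertices has at least as many outgoing edges as vertices. Add an equality constraint for each edge. The size grows by a constant factor, and items 1 and 2 hold.

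Suppose that an assignment violates $v$ of the new constraints. By expansion, at most $v$ variables disagree with the majority value of their cloud. The majority assignment thus violates at most $2v$ of the original constraints, and its input part is within distance $v$ of $z$. Hence $\dist(z,C^{-1}(1))\le v+2v/\kappa$, which is item 3.
\end{proof}

\end{document}
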